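# Smooth Denjoy counterexamples on tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge2$ we construct a $C^\infty$ diffeomorphism of $\mathbb T^d$ obtained from a minimal translation by blowing up exactly one orbit to a sequence of wandering balls. This answers the question of Norton and Sullivan whether diffeomorphisms of Denjoy type can be $C^3$. We also construct a $C^\infty$ non-resonant diffeomorphism of $\mathbb T^2$ with uncountably many minimal sets.

## 1. Introduction

Write $\mathbb T^d=\mathbb R^d/\mathbb Z^d$ and $R_\alpha(z)=z+\alpha$. The vector $\alpha$ is *totally irrational* if $k\cdot\alpha\notin\mathbb Z$ for all nonzero $k\in\mathbb Z^d$. A homeomorphism of $\mathbb T^2$ isotopic to the identity is *non-resonant* if its rotation set is a single totally irrational vector.

Potrie [Po] proved that a non-resonant homeomorphism $f$ is weakly transitive on its nonwandering set $\Omega(f)$. In particular it is transitive if it has no wandering domain. For circle homeomorphisms with irrational rotation number much more is true: the minimal set is unique, and by Denjoy's theorem [De] a $C^2$ diffeomorphism has no wandering interval. We show that both conclusions fail on $\mathbb T^2$, even in class $C^\infty$.

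### Previous results

**Wandering domains.** Following Norton and Sullivan [NS], $f$ has *Denjoy type* if $hf=R_\alpha h$, where $\alpha$ is totally irrational, $h$ is continuous and homotopic to the identity, and the set of points with more than one $h$-preimage is nonempty and countable.

McSwiggen [Mc1, Mc2] constructed diffeomorphisms of $\mathbb T^d$ of class $C^{d+1-\epsilon}$ that are semiconjugate to a minimal translation and have wandering domains. Norton and Sullivan asked whether a diffeomorphism of $\mathbb T^2$ of Denjoy type can be $C^3$, or even $C^{2+\mathrm{Zygmund}}$ (see also [Me2, Question 1.4]). The class $C^{d+1}$ has been regarded as the natural candidate for a Denjoy theorem on $\mathbb T^d$ [Na]. Non-existence is known when the wandering domains are round or have suitably controlled geometry [NS, Na, Me1, Me2].

Wang–Zhang [WZ] and Wang–Yang [WY] constructed smooth and analytic diffeomorphisms that are semiconjugate, but not conjugate, to a minimal translation. These preserve area, so they have no wandering domains. (A sentence in the survey [FS, §1.2] reports smooth and analytic examples with a wandering disc. The only smooth or analytic examples we know of in this circle of questions are the conservative ones just cited.)

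**Minimal sets.** Uniqueness of the minimal set of a non-resonant homeomorphism was asked by Kwakkel [Kw] and left open in [Po]. Avila gave a counterexample, which is presented in [Li], and Liu [Li] gave area-preserving transitive ones. These are constructions of homeomorphisms, and both start from a Denjoy counterexample on the circle.

### New results

Call a compact set $D\subset\mathbb R^d$ *cellular* if it has a basis of open neighbourhoods diffeomorphic to $\mathbb R^d$. The main example is a closed ball.

**Theorem A.** *Let $d\ge2$, let $\mathcal U$ be a neighbourhood of a translation in $\mathrm{Diff}^\infty(\mathbb T^d)$, and let $D$ be cellular. After replacing $D$ by a small homothetic copy in $\mathbb T^d$, there are $f\in\mathcal U$ isotopic to the identity, a totally irrational $\alpha$, a continuous map $h$ homotopic to the identity, and $z_0\in\mathbb T^d$ such that:*

1. *$hf=R_\alpha h$;*
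2. *$h^{-1}(z_0+k\alpha)=f^k(D)$ for all $k\in\mathbb Z$, and every other fibre of $h$ is a single point;*
3. *$\operatorname{diam}f^k(D)\to0$ as $|k|\to\infty$.*

**Corollary.** *For every $d\ge2$ there is a $C^\infty$ diffeomorphism of $\mathbb T^d$ of Denjoy type with a wandering ball $D$. Its nonwandering set $\mathbb T^d\setminus\bigcup_k f^k(\operatorname{int}D)$ is nowhere dense and is its unique minimal set. For $d=2$ this set is a Sierpiński carpet in the torus.*

**Theorem B.** *There is a non-resonant $C^\infty$ diffeomorphism $f$ of $\mathbb T^2$ with uncountably many minimal sets. It has wandering essential annuli, and $f|_{\Omega(f)}$ is not transitive.*

Thus weak transitivity in Potrie's theorem cannot be improved to transitivity, even in class $C^\infty$. In both theorems the rotation vector is produced by the construction. We make no claim about prescribed rotation vectors or real-analytic maps.

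### Method

We use successive conjugations, as Anosov and Katok did [AK]. In their usual scheme, iterates of the limit accumulate on the identity, which excludes wandering domains. Our approximations are instead conjugate to a rational translation composed with a flow that stops on a slab, so $D$ already wanders at every stage.

We perturb the flow so that it drifts slowly through the slab. In dimension one, bounded distortion prevents the slow passage from changing the size of $D$ relative to a fundamental domain. With a transverse direction available, we can contract strongly, make a tiny perturbation, and expand again. This lets us compress $D$ at an arbitrarily small $C^\infty$ cost.

This amplification idea comes from work on renormalizations of near-identity maps by Turaev [Tu] and Berger–Gourmelon–Helfter [BGH]. We prove the localized version that we need. The last step of Theorem B is Avila's twisting trick [Li].

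**Conventions.** Smooth means $C^\infty$. Distances use the maximum norm. A set is *within $r$* of another if it lies in its closed $r$-neighbourhood. The flow of a vector field $X$ is written $e^{tX}$.

## 2. Tools

Fix $q\ge1$ and put
$$M=(\mathbb Z/q)\times\mathbb R\times\mathbb T^{d-1},\qquad T(i,s,y)=(i+1,s+1,y).$$
A *window* is an open set $V\subset\{0\}\times I\times\mathbb T^{d-1}$, where $I$ is an interval of length less than $q$. The sets $T^kV$ have disjoint closures. A vector field or diffeomorphism compactly supported in $V$ is always extended $T$-equivariantly to $\bigcup_kT^kV$, and trivially elsewhere.

### 2.1. Elementary maps

We need vector fields $Y,Z$ on $\mathbb T^{d-1}$, supported in a small cube, such that
$$(e^{tY})_*Z=e^{-t}Z. \tag{1}$$
We use the flattening trick of Muller and Tsuboi. Let $\vartheta:(-1,1)\to\mathbb R$ be an odd diffeomorphism with $\vartheta(t)=t$ near $0$ and $\vartheta(t)=\exp\exp\frac1{1-t}$ near $1$. The functions $1/\vartheta'$ and $\vartheta/\vartheta'$ are flat at $\pm1$. Hence
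$$Z=\frac1{\vartheta'}\,\partial_t,\qquad Y=-\frac{\vartheta}{\vartheta'}\,\partial_t$$
extend smoothly by zero. In the coordinate $\vartheta$ they are $\partial_\vartheta$ and $-\vartheta\partial_\vartheta$, so (1) holds.

If $d>2$, multiply $Z$ by a nonnegative bump function of the other variables, and $Y$ by a bump function equal to $1$ on the support of the first. Relation (1) survives translations, rescalings, permutations of the coordinates, and multiplication of $Z$ by a constant.

Let $0<\rho<1$. A vector field on $M$ is *$\rho$-elementary* if it has the form $\sigma_*\big(u(i,s)Z(y)\big)$, where:

- $u$ is smooth and $T$-invariant;
- $\sigma(i,s,y)=(i,s+\psi(y),y)$ with $\psi$ smooth;
- $Z$ belongs to a pair $(Y,Z)$ satisfying (1), supported in a cube of diameter less than $\rho$ on which $\psi$ oscillates by less than $\rho$.

Its time-one map is a *$\rho$-elementary map*. Such a map commutes with $T$, and its inverse is again $\rho$-elementary. Let $\mathcal G(V,\rho)$ be the group generated by the flows of $\rho$-elementary fields compactly supported in the window $V$.

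**Lemma 1.** *The time-one map of every smooth vector field compactly supported in $V$ is a uniform limit of elements of $\mathcal G(V,\rho)$. In particular, if $V$ is diffeomorphic to $\mathbb R^d$, then any compact subset of $V$ can be mapped into any nonempty open subset of $V$ by an element of $\mathcal G(V,\rho)$.*

*Proof.* Let $\mathfrak g$ be the set of smooth fields compactly supported in $V$ all of whose time-$t$ maps are such limits. It is a vector space, by the product formula $e^{X+X'}=\lim_n(e^{X/n}e^{X'/n})^n$. By Gronwall's inequality, it contains every smooth compactly supported field that is a uniform limit of its elements.

Let $\mathbf v$ be one of $\partial_{y_1},\dots,\partial_{y_{d-1}},\ \partial_{y_1}+\partial_s$. Take $\psi=0$, or, for the last vector, $\psi=y_1+\text{const}$ on the cube. We obtain a nonzero bump function $\varphi\ge0$ such that $\tilde\varphi\mathbf v\in\mathfrak g$ for every sufficiently small rescaled translate $\tilde\varphi$ of $\varphi$ supported in $V$. By convolution and Riemann sums, linear combinations of these $\tilde\varphi$ approximate every function in $C_c^\infty(V)$ uniformly. The vectors $\mathbf v$ form a basis, so the first assertion follows.

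For the second, apply the first to a cut-off radial field in $V\cong\mathbb R^d$. ∎

### 2.2. Switching on a product of elementary maps

**Lemma 2.** *Let $e_1,\dots,e_m$ be $\rho$-elementary maps, put $w_l=e_l\cdots e_1$ and $w_0=\mathrm{id}$, and let $a>0$. For all large $N$ there is a diffeomorphism $\Phi=\Phi_N$ of $M$, preserving $i$, with the following properties.*

1. *$\Phi$ is the identity where $|s|\ge aN$, and where $y$ lies outside the cubes of the $e_l$. On $|s|\le aN/2$ we have $\Phi^{\pm1}=w_m^{\pm1}$.*
2. *On each slab $|s-s_0|\le q$, the map $\Phi$ is at distance less than $\rho$ from one of the $w_l$.*
3. *The map $C_N=T^{-1}\Phi T\Phi^{-1}$ is supported in $aN/2<|s|<aN$. Written in the coordinate $x=\varepsilon s$, where $\frac1{2N}\le\varepsilon\le\frac1N$, it tends to the identity in $C^\infty$ as $N\to\infty$.*

*Proof.* Choose disjoint closed intervals $I_m<\dots<I_1$ in $(a/2,a)$. Fix $l$, write $e_l=\sigma e^{uZ}\sigma^{-1}$, and let $Y$ be the partner of $Z$. Choose even smooth functions $\theta,\varphi:\mathbb R\to[0,1]$ such that:

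- $\theta(t)=1$ for $|t|\le\min I_l$, and $\theta(t)=0$ for $|t|\ge\max I_l$;
- $\varphi$ is supported in $\pm I_l$ and equals $1$ near $\operatorname{supp}\theta'$.

Define
$$\Psi(i,s,y)=\big(i,\ s,\ e^{\sqrt N\varphi(s/N)Y}\,e^{\theta(s/N)u(i,s)Z}\,y\big),\qquad \Phi^{(l)}=\sigma\Psi\sigma^{-1}.$$
The map $\Phi^{(l)}$ moves points by less than $\rho$.

For large $N$, we have $\varphi(s/N)=1$ wherever $\theta(\frac{s+1}N)\ne\theta(\frac sN)$. By (1) and the $T$-invariance of $u$,
$$T^{-1}\Psi T\Psi^{-1}(i,s,y)=(i,s,e^{c_1Y}e^{c_2Z}y),$$
where
$$c_1=\sqrt N\Big(\varphi(\tfrac{s+1}N)-\varphi(\tfrac sN)\Big),\qquad c_2=e^{-\sqrt N}\Big(\theta(\tfrac{s+1}N)-\theta(\tfrac sN)\Big)u(i,s).$$
As functions of $x=\varepsilon s$, these have $C^r$ norms $O(N^{-1/2})$ and $O(N^re^{-\sqrt N})$, for every $r$. In the same coordinate, $\sigma$ is $(x,y)\mapsto(x+\varepsilon\psi(y),y)$, which tends to the identity. Since $\sigma$ commutes with $T$, property 3 holds for $\Phi^{(l)}$.

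Put $\Phi=\Phi^{(m)}\cdots\Phi^{(1)}$. All the maps involved change $s$ by a bounded amount, while the zones $\pm NI_l$ are at mutual distances of order $N$. This gives property 1. It also shows that, on any slab of bounded width, $\Phi=\Phi^{(l)}w_{l-1}$ for some $l$. Property 2 follows. So does property 3, because $w_{l-1}$ commutes with $T$. ∎

### 2.3. Opening a stopped flow

Let $b:\mathbb T\to[0,\infty)$ be smooth and vanish on a set of measure at least $1/2$. For each $N\ge1$ there is a unique $\varepsilon=\varepsilon_N>0$ with $\int_{\mathbb T}dx/(b+\varepsilon)=N$. The flow of $(b+\varepsilon)\partial_x$ then has period $N$, and
$$\frac1{2N}\le\varepsilon\le\frac1N,\qquad \int_{\{b>0\}}\frac{dx}{b+\varepsilon}=o(N). \tag{2}$$
The last estimate follows from dominated convergence applied to $\varepsilon/(b+\varepsilon)$.

## 3. Proof of Theorem A

### 3.1. Stages

A *stage* $S$ consists of a smooth diffeomorphism $H$ of $\mathbb T^d$, a vector $\alpha\in\mathbb Q^d$, a direction $j\in\{1,\dots,d\}$, an integer $Q\ge20$, a smooth function $b:\mathbb T\to[0,\infty)$, and an open box $W\subset\mathbb T^{d-1}$ with sides at most $1/20$.

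Write points as $z=(x,y)$, where $x=z_j$ and $y=\pi(z)$ collects the other coordinates. Let $q$ be the order of $\alpha$ in $\mathbb T^d$, and let $B^s$ be the flow of $b(x)\partial_x$. We require:

- **(S1)** $Q\alpha_j\in\mathbb Z$, the function $b$ is $1/Q$-periodic, and $\{b>0\}=J+\mathbb Z/Q$ for an interval $J=(x_-,x_+)$ of length at most $1/(2Q)$.
- **(S2)** The tubes $(\mathbb T\times\overline W)+i\alpha$, for $i\in\mathbb Z/q$, are pairwise disjoint.
- **(S3)** For some $x_*\in J$, the set $\Delta=H^{-1}(D)$ lies in $\{B^s(x_*,y):|s|<q/2,\ y\in W\}$.

Here and below, $\mathbb Z/Q$ added to a subset of the circle means $\frac1Q\mathbb Z$. The map of the stage is
$$f=HPH^{-1},\qquad P=R_\alpha B^1.$$
Let $K=[-1/Q,1/Q]\times(\overline W-\overline W)$, a box centred at $0\in\mathbb R^d$. The *cells* of $S$ are the sets $H(z+6K)$, for $z\in\mathbb T^d$. Each fibre of the final semiconjugacy will lie in a cell of every stage.

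**Proposition 3.** *Let $S$ be a stage, let $j'\ne j$, and let $\eta>\limsup_{|k|\to\infty}\operatorname{diam}f^k(D)$. There is an integer $k_0$ such that, for every large multiple $N$ of $q^2$, there is a stage $S'$ with direction $j'$ and vector $\alpha'=\alpha+\mathbf e_j/N$ satisfying:*

- **(a)** *$f'\to f$ in $C^\infty$ as $N\to\infty$.*
- **(b)** *$K'\subset\frac12K$, and $H'^{-1}(z)\in H^{-1}(z)+3K$ for all $z$.*
- **(c)** *$\operatorname{diam}f'^k(D)<\eta$ for $|k|>k_0$, and $\operatorname{diam}f'^k(D)\le\eta/3$ for $|k|\ge N$.*
- **(d)** *Every cell of $S'$ is within $\eta$ of a point or of one of the sets $f^k(D)$.*

We prove this in §§3.2–3.5.

### 3.2. Choices made before $N$

**Flow coordinates.** For $0\le\varepsilon\le1$, let $\gamma_\varepsilon$ solve $\gamma'=b(\gamma)+\varepsilon$ with $\gamma(0)=x_*$. Define
$$\iota_\varepsilon:M\to\mathbb T^d,\qquad \iota_\varepsilon(i,s,y)=(\gamma_\varepsilon(s),y)+i\alpha.$$
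On each sheet $i=\text{const}$, this map is $\Lambda$-Lipschitz, where $\Lambda=1+\max b$. We have $\iota_0T=P\iota_0$. By (S3), $\Delta=\iota_0(\Delta_0)$ for a compact set $\Delta_0\subset\{0\}\times(-q/2,q/2)\times W$.

The Hausdorff limit points of $P^k\Delta$ as $|k|\to\infty$ are exactly the *end sets* $(\{x_\pm\}\times\pi\Delta)+i\alpha$. Their images under $H$ therefore have diameter less than $\eta$. Choose $0<a<1/(8Q)$ such that:

- $H$ maps sets of diameter at most $4a$ to sets of diameter at most $\eta/3$;
- $H$ maps the closed $2a$-neighbourhood of each end set to a set of diameter less than $\eta$;
- the open $a$-neighbourhood $W_0$ of $\pi\Delta$ has closure in $W$.

Choose $k_0>3q$ such that $|\gamma_0(s)-x_\pm|<a$ whenever $\pm s\ge k_0-3q$.

Since $D$ is cellular, there is a window $V\supset\Delta_0$, diffeomorphic to $\mathbb R^d$, with closure in $\{0\}\times(-q/2,q/2)\times W_0$, such that
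$$\iota_0(T^kV)\text{ is within }a/2\text{ of }P^k\Delta\qquad\text{for }|k|\le k_0+q. \tag{3}$$
Fix $\rho<a/\Lambda$ smaller than the distance from the $y$-projection of $V$ to the complement of $W_0$. The cube of any nonzero $\rho$-elementary field supported in $V$ then lies in $W_0$.

**The next flow.** Fix $o\in V$. Since $j'\ne j$, the coordinate $z_{j'}$ is one of the $y$-coordinates. Let $o_{j'}$ be its value at $o$. Choose a multiple $Q'$ of $q$ so large that:

- the cube of radius $1/Q'$ about $o$ lies in $V$;
- $[-1/Q',1/Q']^d\subset\frac12K$;
- $14\Lambda/Q'$ is smaller than $a$, than the distance between any two tubes in (S2), and than the gap between the $s$-projections of $V$ and $T^qV$.

Let $J'$ be the open interval of length $1/(2Q')$ centred at $o_{j'}$. Choose a smooth $1/Q'$-periodic function $\zeta:\mathbb T\to[0,1]$, positive exactly on $J'+\mathbb Z/Q'$ and equal to $1$ near $o_{j'}$. Let $\Theta^t$ be the flow of $\zeta(z_{j'})\partial_{z_{j'}}$, both on $\mathbb T^d$ and on the sheet $i=0$ of $M$. On $\mathbb T^d$ it commutes with $R_\alpha$ and with all translations in direction $j$.

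Let $O$ be an open cube about $o$, of radius $r<1/(4Q')$, on which $\zeta=1$. The derivative of a one-dimensional flow is the ratio of the final and initial speeds. Hence
$$\Theta^t(O)\subset V,\qquad \Theta^t|_O\text{ is 1-Lipschitz},\qquad \Theta^n(O)\cap O=\emptyset \tag{4}$$
for all $t\in\mathbb R$ and all integers $n\ne0$.

**Two compressions.** By Lemma 1, choose $g_1\in\mathcal G(V,\rho)$ with $g_1\Delta_0\subset O$. Write $g_1^{-1}$ as a product of generators. Choose $0<\delta<\rho/2$ so that each partial product maps sets of diameter at most $2\delta$ to sets of diameter less than $\rho$.

By Lemma 1 again, choose $g_2\in\mathcal G(O,\rho)$ such that $g=g_2g_1$ satisfies
$$g\Delta_0\subset O,\qquad\operatorname{diam}g\Delta_0<\delta. \tag{5}$$
Write $g^{-1}=g_1^{-1}g_2^{-1}=e_m\cdots e_1$ by concatenating the two products, and put $w_l=e_l\cdots e_1$. The factors of $g_2^{-1}$ act first, and they fix $V\setminus O$ pointwise. Therefore
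$$F\subset V\setminus O,\quad\operatorname{diam}F\le2\delta\quad\Longrightarrow\quad\operatorname{diam}w_l(F)<\rho\ \text{ for all }l. \tag{6}$$

All these objects are now fixed. From here on, $N$ is a sufficiently large multiple of $q^2$.

### 3.3. The new stage

**Opening the flow.** Take $\varepsilon=\varepsilon_N$ from §2.3 and write $\gamma=\gamma_\varepsilon$, $\iota=\iota_\varepsilon$. Let $P_N$ be $R_\alpha$ composed with the time-one map of $(b+\varepsilon)\partial_x$. Then $\iota T=P_N\iota$, and $P_N\to P$ in $C^\infty$. By (S2), $\iota$ is injective on $\{|s|<N/2,\ y\in W\}$.

By (2), $\gamma$ is affine with slope $\varepsilon$ on each of the two intervals $aN/2\le\pm s\le2aN$. For $0\le s\le 2aN$ we have $\gamma_0(s)\le\gamma(s)\le x_++2a$, and symmetrically for negative $s$. Consequently
$$\iota\big(\{i\}\times\{k_0-3q\le\pm s\le2aN\}\times W_0\big)\text{ is within }2a\text{ of an end set}. \tag{7}$$

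On compact sets, $\iota\to\iota_0$ smoothly. Thus $\Delta=\iota(\Delta_N)$ for compact sets $\Delta_N\subset V$ converging to $\Delta_0$. For large $N$, (5) holds with $\Delta_N$ in place of $\Delta_0$, and (3) holds with $\iota$ and $a$ in place of $\iota_0$ and $a/2$.

We now make three changes of coordinates.

**First change.** Apply Lemma 2 to $e_1,\dots,e_m$ and $a$. Let $\widehat\Phi=\iota\Phi\iota^{-1}$ on $\iota\{|s|<N/2,\ y\in W\}$, extended by the identity. Since $\gamma$ is affine with slope $\varepsilon$ near the support of $C_N$, Lemma 2(3) gives
$$\widehat\Phi P_N\widehat\Phi^{-1}\to P\quad\text{in }C^\infty. \tag{8}$$

**Second change.** Define a circle diffeomorphism $\ell$ by $\ell(\gamma(s))=x_*+s/N$, and put $L(x,y)=(\ell(x),y)$. The map $\ell$ fixes $x_*$ and commutes with translation by $1/Q$. Hence $LP_NL^{-1}=R_{\alpha'}$. Write
$$\lambda=L\iota,\qquad\lambda(i,s,y)=(x_*+s/N,\ y)+i\alpha.$$

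**Third change.** Fix a smooth $1/Q$-periodic function $v$, independent of $N$, with $v(\xi)=x_*-\xi$ for $|\xi-x_*|\le2a$. Put $A(z)=\Theta^{v(z_j)}(z)$. This is a diffeomorphism, since $\Theta$ preserves $z_j$.

Define
$$H'=H\widehat\Phi L^{-1}A,\qquad b'=\zeta/N,\qquad\text{so that}\quad P'=R_{\alpha'}\Theta^{1/N}.$$
Let $W'$ be the projection of $\lambda(O)$ along direction $j'$. Its side in direction $j$ is $2r/N$, and any other sides are $2r$.

**These data form a stage.** Condition (S1) holds because $\alpha'_{j'}=\alpha_{j'}$ and $q\mid Q'$.

Suppose $k\alpha'_j\in\mathbb Z$. Then $k/N\in\frac1q\mathbb Z$, so $k$ is a multiple of $N/q$, and hence of $q$. Thus $k\alpha_j\in\mathbb Z$, and so $N\mid k$. It follows that $\alpha'$ has order $q'=N$, and that the $j$-th coordinates of its $N$ multiples are distinct multiples of $1/N$. Since $2r<1$, (S2) holds.

Finally, $\Phi^{-1}=g$ on $V$, so
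$$\Delta'=H'^{-1}(D)=A^{-1}\lambda(g\Delta_N). \tag{9}$$
At a point $\lambda(0,s,y)\in\lambda(O)$, the map $A^{-1}$ acts as $\Theta^{s/N}$. So every point of $\Delta'$ is reached from $\{z_{j'}=o_{j'}\}$ in $\Theta$-time at most $r+q/N<1/2$ in absolute value. As $B'^s=\Theta^{s/N}$, this is (S3).

### 3.4. Proof of (a) and (b)

Since $v$ is invariant under translation by $\alpha_j$,
$$AP'^kA^{-1}(z)=R_{\alpha'}^k\,\Theta^{\,k/N+v(z_j+k/N)-v(z_j)}(z). \tag{10}$$
For $k=1$ the exponent is $\chi(z_j)$, where $\chi(\xi)=1/N+v(\xi+1/N)-v(\xi)$. This function is $O(1/N)$ in every $C^r$ norm, and it vanishes within $3a/2$ of $x_*+\mathbb Z/Q$.

By (2), $\ell(J)$ is within $a/2$ of $x_*$. So near the support of $\chi\circ\ell$, the map $\ell$ is locally affine with slope $1/(\varepsilon N)\in[1,2]$. Hence
$$E_N(z)=\Theta^{\chi(\ell(z_j))}(z)$$
tends to the identity in $C^\infty$.

On the support of $\widehat\Phi$, the value $\ell(z_j)$ is within $a$ of $x_*+\mathbb Z/Q$. Thus $E_N$ and $\widehat\Phi$ have disjoint supports, and they commute. Therefore
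$$f'=H\widehat\Phi P_NE_N\widehat\Phi^{-1}H^{-1}=H\big(\widehat\Phi P_N\widehat\Phi^{-1}\big)E_NH^{-1}.$$
With (8), this proves (a).

The half-sides of $K'$ are at most $1/Q'$, so $K'\subset\frac12K$. Each of $\widehat\Phi^{-1}$, $L$ and $A^{-1}$ moves points by vectors in $K$:

- $\widehat\Phi$ is supported in the disjoint boxes $([x_--2a,x_++2a]\times W)+i\alpha$ and preserves each of them;
- $\ell$ is increasing and fixes every point of $x_*+\mathbb Z/Q$;
- $A^{\pm1}$ moves points by vectors in $K'$.

This proves (b).

### 3.5. Proof of (c) and (d)

**The iterates of $D$.** Write $k=k'+nN$ with $-N/2<k'\le N/2$. By (9) and (10),
$$f'^k(D)=H\widehat\Phi\,\iota(T^{k'}F),\qquad F=\{\Theta^{t(s)}(0,s,y):(0,s,y)\in g\Delta_N\},$$
where
$$t(s)=n+\frac{k'}N+v\Big(x_*+\frac{s+k'}N\Big)-v\Big(x_*+\frac sN\Big).$$
The oscillation of $t$ on $|s|<q/2$ is $O(1/N)$, uniformly in $k$. By (4) and (5), $F\subset V$ and $\operatorname{diam}F\le2\delta$. There are three cases.

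*Case 1: $|k'|>aN+q$.* Then $\widehat\Phi$ is the identity on $\iota(T^{k'}F)$, and this set has diameter at most $2\Lambda\delta<a$. So $\operatorname{diam}f'^k(D)\le\eta/3$.

*Case 2: $|k'|\le aN+q$ and $n\ne0$.* Both arguments of $v$ lie in the interval where $v(\xi)=x_*-\xi$. So $t\equiv n$, and $F\cap O=\emptyset$ by (4). By (6) and Lemma 2(2), $\operatorname{diam}\Phi(T^{k'}F)\le3\rho$. The image of this set under $\iota$ has diameter at most $3a$. Again $\operatorname{diam}f'^k(D)\le\eta/3$.

*Case 3: $|k'|\le aN+q$ and $n=0$.* Each $w_l$ preserves $T^kV$. By Lemma 2, $\Phi(T^kF)$ lies in one sheet, in $\{|s-k|\le q/2+\rho,\ y\in W_0\}$. If $|k|>k_0$, then (7) and the choice of $a$ give $\operatorname{diam}f'^k(D)<\eta$.

Case 3 cannot occur when $|k|\ge N$. This proves (c).

**The cells.** A cell of $S'$ has the form $H\widehat\Phi(\Sigma)$, where
$$\Sigma=L^{-1}A(z+6K')\subset L^{-1}(z+7K').$$
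The half-side of $K'$ in direction $j$ is at most $1/(NQ')$, and $\ell^{-1}$ is $\Lambda N$-Lipschitz. Hence $\operatorname{diam}\Sigma\le14\Lambda/Q'<a$.

Write the set of points of $\Sigma$ moved by $\widehat\Phi$ as $\iota(\Sigma_0)$, with $\Sigma_0\subset\{|s|<aN,\ y\in W_0\}$. By the choice of $Q'$, the set $\Sigma_0$ lies in one sheet. Its $s$-projection has diameter at most $14/Q'$.

If $\Sigma_0$ is empty, the cell has diameter at most $\eta/3$.

Suppose $\Sigma_0$ contains a point with $|s|>k_0$. Since $\Phi$ changes $s$ by at most $q+\rho$, (7) applies to $\Sigma_0\cup\Phi\Sigma_0$. So $\widehat\Phi(\Sigma)$ is within $3a$ of an end set, and hence within $4a$ of some $P^k\Delta$.

In the remaining case, $\Sigma_0$ is nonempty and lies in $\{|s|\le k_0\}$, where $\Phi=g^{-1}$. So $\Sigma_0\subset\bigcup_kT^kV$. By the choice of $Q'$, it lies in a single $T^kV$, with $|k|\le k_0+q$. The set $\Phi\Sigma_0$ lies there too. By (3), $\widehat\Phi(\Sigma)$ is within $2a$ of $P^k\Delta$.

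Applying $H$ gives (d), and Proposition 3 is proved. ∎

### 3.6. Passing to the limit

For the initial stage, take a large prime $q$ and a vector $\alpha^{(0)}$, close to the given translation vector, whose coordinates lie in $\frac1q\mathbb Z\setminus\mathbb Z$. Take $H=\mathrm{id}$, $j=1$, $Q=q$, and a cube $W$ of side $1/(2q)$. Choose $b$ as in (S1), so small that the map of the stage lies in the interior of $\mathcal U$. A small copy of $D$ can be placed so that (S3) holds.

Apply Proposition 3 repeatedly, with $\eta_n=2^{-n}$ and with the direction running cyclically through $1,\dots,d$. By (c), the hypothesis holds at every step. We obtain stages $S_n$, with maps $f_n$ and vectors $\alpha^{(n)}$. Let $k_n$ and $N_n$ denote the values of $k_0$ and $N$ in the step from $S_n$ to $S_{n+1}$. Taking the $N_n$ successively large enough, we arrange three things.

First, by (a), the $f_n$ converge in $\mathrm{Diff}^\infty(\mathbb T^d)$ to some $f\in\mathcal U$. Each $f_n$ is isotopic to the identity, so $f$ is too.

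Second, $\alpha^{(n)}$ converges to a totally irrational vector $\alpha$. To arrange this, assign injectively to each nonzero $\mathbf k\in\mathbb Z^d$ a step $n$ whose direction $j$ has $\mathbf k_j\ne0$. For large $N_n$ we have $\mathbf k\cdot\alpha^{(n+1)}\notin\mathbb Z$. Sufficiently small later increments preserve this in the limit.

Third,
$$\operatorname{diam}f_n^k(D)<\eta_m\qquad\text{whenever }n>m\text{ and }|k|>k_m. \tag{11}$$
Indeed, when we pass from $f_n$ to $f_{n+1}$, property (c) handles all $|k|>k_n$. Finitely many strict inequalities remain, and these persist by (a), because $k_n$ does not depend on $N_n$.

Letting $n\to\infty$ in (11) proves assertion 3 of Theorem A.

By (b), the maps $h_n=H_n^{-1}$ converge uniformly to a map $h$ with $h(z)\in h_n(z)+6K_n$. The case $n=0$ shows that $h$ is homotopic to the identity, and hence surjective. We have $h_nf_n=P_nh_n$, and $P_n\to R_\alpha$ uniformly. Thus $hf=R_\alpha h$.

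By (S3), $\operatorname{diam}h_n(D)\to0$. So $h(D)$ is a point $z_0$, and $f^k(D)\subset h^{-1}(z_0+k\alpha)$.

Let $F$ be a fibre of $h$ with more than one point, and choose $m$ with $\operatorname{diam}F>3\eta_m$. For each $n>m$, the fibre lies in a cell of $S_{n+1}$. By (d), it is within $\eta_n$ of some $f_n^{k(n)}(D)$. That set has diameter greater than $\eta_m$, so $|k(n)|\le k_m$ by (11). Some value $k$ therefore occurs infinitely often, and $F\subset f^k(D)$. This proves assertion 2 and completes the proof of Theorem A. ∎

*Proof of the Corollary.* Let $D$ be a ball and put $\Gamma=\mathbb T^d\setminus\bigcup_kf^k(\operatorname{int}D)$. Points outside $\Gamma$ are wandering. Every nonempty compact invariant set maps onto $\mathbb T^d$ under $h$, so it contains all one-point fibres.

These fibres are dense in $\Gamma$. Indeed, a connected neighbourhood of a point of $\partial f^k(D)$ has connected image under $h$, and this image is not a point. It is therefore uncountable, and so is not contained in the orbit of $z_0$.

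Hence $\Gamma=\Omega(f)$ is the unique minimal set. Its boundary is nonempty, compact and invariant, so it equals $\Gamma$. ∎

## 4. Proof of Theorem B

The main step is a smooth substitute for the product of a Denjoy counterexample with the identity.

**Proposition 4.** *There are disjoint closed vertical annuli $\mathcal A_0,\mathcal A_1\subset\mathbb T^2$, a smooth diffeomorphism $f_*$ isotopic to the identity, a totally irrational vector $(\alpha,\beta)$, and a map $h=(h^1,h^2)$ such that*
$$hf_*=R_{(\alpha,0)}h,\qquad h^1(\mathcal A_0)=\{a_0\},\qquad h^1(\mathcal A_1)=\{a_0+\beta\}$$
*for some $a_0$. The map $h$ is a uniform limit of diffeomorphisms homotopic to the identity.*

This time every stage flows horizontally, so the next flow must itself be built from elementary maps. Throughout this section we apply §2 with one sheet: $M=\mathbb R\times\mathbb T$ and $T(s,y)=(s+1,y)$.

### 4.1. Horizontal flows

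**Lemma 5.** *Let $\rho>0$ be small, and let $I_0\subset(0,\frac12)$ and $I_1\subset(\frac12,1)$ be compact intervals. There are a smooth $\frac12$-periodic function $\zeta\ge0$ and a diffeomorphism $g$ with the following properties, where $\Theta^t$ is the flow of $\zeta(s)\partial_s$.*

1. *$\{\zeta>0\}=J'+\frac12\mathbb Z$, where $J'$ is an interval centred at $\frac14$ of length at most $\frac14$.*
2. *$g(I_i\times\mathbb T)\subset\{\Theta^t(\frac14+\frac i2,y):|t|<\frac14,\ y\in\mathbb T\}$ for $i=0,1$.*
3. *Each of $g$, $g^{-1}$ and $\Theta^1$ is a product of $\rho$-elementary maps supported away from $\mathbb Z\times\mathbb T$, all of whose partial products change $y$ by at most $2\rho$.*

*Proof.* Use coordinates centred at a point with $s\in\{\frac14,\frac34\}$. Let $\sigma(s,y)=(s+\psi(y),y)$, with $\psi(y)=y$ near $0$. The field $Z$ of §2.1 is constant near $0$. So there is an elementary map $\kappa=e^{uZ}$, with arbitrarily small support and cube, that equals $(s,y)\mapsto(s,y-s)$ near the origin. Then $\omega=\sigma\kappa\sigma$ is the quarter turn $(s,y)\mapsto(y,-s)$ near the origin, on a neighbourhood whose size does not depend on the chosen centre.

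Let $\zeta_0(y)\partial_y$ be a sufficiently small rescaled copy of $Z$, and let $u_0$ be any smooth function supported sufficiently near $0$. Let $e$ be the time-one map of $u_0(-s)\zeta_0(y)\partial_y$. The time-one map of $u_0(y)\zeta_0(s)\partial_s$ is then
$$\omega e\omega^{-1}=(\sigma\kappa\sigma^{-1})(\sigma^2e\sigma^{-2})(\sigma\kappa^{-1}\sigma^{-1}).$$
This is a product of three $\rho$-elementary maps, provided the supports were chosen small enough.

Let $\zeta$ be the sum of the translates of $\zeta_0$ centred at the points of $\frac14+\frac12\mathbb Z$. A fine partition of unity in $y$ writes $\zeta(s)\partial_s$ as a finite sum of commuting fields of the type just considered. So $\Theta^1$ is a product of such triples. Each complete triple preserves $y$, which gives property 3 for $\Theta^1$.

Next choose a field $X(s)\partial_s$, compactly supported in $0<s<1$, whose time-one map satisfies property 2. Cover $\mathbb T$ by intervals $U_l$ of length less than $\rho$, such that distinct intervals with indices of the same parity are disjoint. Take a subordinate partition of unity $(u_l)$.

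The time-one map of $X\partial_s$ is the product of the commuting time-one maps of $u_l(y)X(s)\partial_s$. Order the even indices first. By Lemma 1, replace each factor by a close approximation which is a product of $\rho$-elementary maps supported in $(0,1)\times U_l$. The resulting map $g$ still satisfies property 2. Within each parity class, any partial product changes $y$ by less than $\rho$. This gives property 3 for $g$ and $g^{-1}$. ∎

### 4.2. Proof of Proposition 4

An *annular stage* consists of a smooth diffeomorphism $H$ of $\mathbb T^2$ homotopic to the identity, a reduced fraction $\alpha=p/q$, an odd multiple $\beta\in(0,1)$ of $1/(2q)$, and a smooth $1/(2q)$-periodic function $b\ge0$. Let $B^s$ be the flow of $b(x)\partial_x$. We require:

- $\{b>0\}=J+\frac1{2q}\mathbb Z$, where $J$ is an interval of length at most $1/(4q)$;
- there are $x_0\in J$ and $x_1\in J+\beta$ such that
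$$H^{-1}(\mathcal A_i)\subset\{B^s(x_i,y):|s|<\tfrac14,\ y\in\mathbb T\},\qquad i=0,1. \tag{12}$$

The map of the stage is $HPH^{-1}$, where $P=R_{(\alpha,0)}B^{1/q}$. To start, take $H=\mathrm{id}$, $p/q=0/1$, $\beta=1/2$, any admissible $b$, and two thin annuli satisfying (12).

Given an annular stage and a small $\rho>0$, we construct a new stage for each large $N$ with $pN+1\equiv0\pmod q$. Put $p'=(pN+1)/q$, so that
$$qp'-pN=1. \tag{13}$$

**Opening the flow and adjusting the phases.** Choose a smooth function $c$, with support disjoint from that of $b$, such that $c(x+\frac1{2q})=-c(x)$ and $\int_{x_0}^{x_1}c=1$. This is possible because an odd number of gaps separates $x_0$ from $x_1$. Choose $0<a<1/(16q)$ so that $c$ vanishes within $2a$ of $\operatorname{supp}b$.

With $\varepsilon=\varepsilon_N$ and $t\in[0,2)$, define
$$b_N=\Big(\frac1{b+\varepsilon}+tc\Big)^{-1},\qquad s(x)=\frac14+\int_{x_0}^x\frac{d\xi}{b_N(\xi)}.$$
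For large $N$ we have $b_N>0$ and $s(x+1/q)=s(x)+N/q$. Moreover $b_N\to b$ in $C^\infty$, uniformly in $t$. There are two values of $t$ for which $s(x_1)\in\frac34+\mathbb Z$. Take either one.

In the coordinates $(s,y)$, the torus is $M/T^N$. Let $P_N$ be $R_{(\alpha,0)}$ composed with the time-$1/q$ map of $b_N\partial_x$. Then $P_N\to P$, and in these coordinates $P_N=T^{p'}$.

By (12), there are compact intervals $I_0\subset(0,\frac12)$ and $I_1\subset(\frac12,1)$, independent of $N$, such that the $s$-projection of $H^{-1}(\mathcal A_i)$ lies in an integer translate of $I_i$. Take $g$ and $\Theta$ from Lemma 5, and put
$$U=g^{-1}\Theta^1g.$$
This map commutes with $T$ and is the identity near $\mathbb Z\times\mathbb T$.

**The conjugacy.** Apply Lemma 2 to the product representing $U$. Modify the resulting $\Phi$ by setting it equal to $U$ on $s\ge0$. Thus $\Phi=\mathrm{id}$ for $s\le-aN$, and $\Phi=U$ for $s\ge-aN/2$.

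Put $n_k=\lfloor kN/q\rfloor$ and define
$$\Xi_1=T^{n_k}\Phi T^{-n_k}U^k\qquad\text{on }[n_{k-1},n_k]\times\mathbb T.$$
Each formula maps its strip diffeomorphically onto itself. Two consecutive formulas both equal $U^{k+1}$ on a neighbourhood of $s=n_k$ whose width is of order $N$. So $\Xi_1$ is a diffeomorphism of $M$. Since $n_{k+q}=n_k+N$,
$$\Xi_1\,T^NU^{-q}\,\Xi_1^{-1}=T^N. \tag{14}$$

By (13), $\delta_k=p'+n_k-n_{k+p}$ is $0$ or $1$. On the $k$-th strip,
$$\Xi_1\,T^{p'}U^{-p}\,\Xi_1^{-1}=T^{n_{k+p}}\Phi T^{\delta_k}\Phi^{-1}T^{-n_k}=T^{p'}\big(T^{n_k}C_N^{\delta_k}T^{-n_k}\big), \tag{15}$$
where $C_N=T^{-1}\Phi T\Phi^{-1}$. The last factor is supported in the zone $-aN<s-n_k<-aN/2$.

By (2) and the choice of $a$, we have $b=c=0$ on this zone. So $x$ is an affine function of $s$ there, with slope $\varepsilon$. By Lemma 2(3), the map (15), read in the coordinates $(x,y)$, tends to $P$ in $C^\infty$.

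Define $A=\Theta^{-qk/N}$ on $[k,k+1]\times\mathbb T$, for $k\in\mathbb Z$. This is a diffeomorphism, because $\zeta$ vanishes near $\mathbb Z$. By (13),
$$AT^NA^{-1}=T^N\Theta^{-q},\qquad A\,T^{p'}\Theta^{1/N}A^{-1}=T^{p'}\Theta^{-p}.$$
Put $\Xi=\Xi_1g^{-1}A$. By (14), $\Xi$ commutes with $T^N$. It conjugates $T^{p'}\Theta^{1/N}$ to the map (15).

**The new stage.** Let $\mathbf s(x,y)=(s(x),y)$ and $\mathbf r(x,y)=(N(x-x_0),y)$. Define
$$H'=H\mathbf s^{-1}\Xi\,\mathbf r,\qquad\alpha'=\frac{p'}N,\qquad\beta'=\frac{s(x_1)-s(x_0)}N,\qquad b'(x)=\frac{\zeta(N(x-x_0))}N.$$
By (13), $p'/N$ is reduced. By the choice of $t$, the number $\beta'$ is an odd multiple of $1/(2N)$.

The annuli $H^{-1}(\mathcal A_i)$ lie in $\{b>0\}$, so they avoid the transition zones. Hence $\Xi_1^{-1}$ acts on each of them as a power of $U$, and $\Xi^{-1}$ acts on each as $\Theta^{t_i}g$ for some real $t_i$. Lemma 5(2) now gives (12) for the new data, with base points corresponding to $\Theta^{t_i}(s(x_i))$.

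The new stage has the following three properties.

- Its map tends to the old map in $C^\infty$ as $N\to\infty$, by (15).
- We have $\alpha'=\alpha+1/(qN)$ and $\beta'=\beta+O(1/N)$. For the second estimate, the integral of $1/(b+\varepsilon)$ from $x_0$ to $x_0+\beta$ is $N\beta$, and its integral from $x_0+\beta$ to $x_1$ stays bounded.
- The maps $H'^{-1}$ and $H^{-1}$ differ by at most $2/q$ horizontally, on the cylinder $\mathbb R\times\mathbb T$, and by at most $20\rho$ vertically. Indeed, $x_0+s(x)/N$ differs from $x$ by at most $1/q+1/N$, and $\Xi$ changes $s$ by a bounded amount. The vertical bound follows from Lemmas 2(2) and 5(3), together with $U^k=g^{-1}\Theta^kg$. In particular, $H'$ is homotopic to the identity.

**The limit.** Iterate with summable values of $\rho$ and rapidly increasing values of $N$. The maps converge smoothly to a diffeomorphism $f_*$, the maps $H^{-1}$ converge uniformly to a map $h$, and the pairs $(\alpha,\beta)$ converge. The identities in Proposition 4 follow from the conjugacy relations and (12), since $|J|\to0$.

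It remains to make the limit pair totally irrational. Devote one step to each nonzero $(k_1,k_2)\in\mathbb Z^2$, taking $N>|k_1|+|k_2|$. If $k_2=0$, then $k_1\alpha'\notin\mathbb Z$. If $k_2\ne0$, the two choices of $t$ give values of $\beta'$ that differ by $1/N$, so one of them satisfies $k_1\alpha'+k_2\beta'\notin\mathbb Z$. Sufficiently large later values of $N$ preserve this in the limit. ∎

### 4.3. Twisting in the wandering annuli

We now follow Avila's idea. Choose a smooth function $u:\mathbb T\to[0,1]$ equal to $1$ on the closed band running from $\mathcal A_0$ to $\mathcal A_1$, and to $0$ on the other closed band between them. Put
$$\tau(x,y)=(x,y+u(x)),\qquad f=f_*\tau.$$
The diffeomorphism $\tau$ is isotopic to the identity, preserves each $\mathcal A_i$, and is the identity outside their interiors. Hence $h^1f=h^1+\alpha$. The annuli $f^k(\mathcal A_i)=f_*^k(\mathcal A_i)$ are pairwise disjoint, since their images under $h^1$ are distinct points.

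**The rotation vector.** Use tildes for lifts to $\mathbb R^2$, chosen so that $\tilde h\tilde f_*=\tilde h+(\alpha,0)$ and $\tilde\tau(x,y)=(x,y+u(x))$. Then
$$\tilde h\tilde f=\tilde h+(\alpha,\phi),\qquad\phi=\tilde h^2\tilde\tau-\tilde h^2.$$
The function $\phi$ is continuous on $\mathbb T^2$ and equals $u$ outside $\mathcal A_0\cup\mathcal A_1$.

Each diffeomorphism approximating $h$ lifts to an end-preserving homeomorphism of the cylinder. On a band, its first coordinate attains its extreme values on the boundary. Passing to the limit, $h^1$ maps the first band into $[a_0,a_0+\beta]$ and the second into $[a_0+\beta,a_0+1]$.

Let $\mu$ be an $f$-invariant probability measure. Its image under $h^1$ is Lebesgue measure. So the two annuli have measure zero, the first band has measure $\beta$, and $\int\phi\,d\mu=\beta$. Since this holds for every $\mu$, the Birkhoff averages of $\phi$ converge uniformly to $\beta$. As $\tilde h-\mathrm{id}$ is bounded,
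$$\frac{\tilde f^n(z)-z}n\longrightarrow(\alpha,\beta)\quad\text{uniformly in }z.$$
Thus $f$ is non-resonant.

**The minimal sets.** Let
$$\Gamma=\mathbb T^2\setminus\bigcup_{k\in\mathbb Z}f^k(\operatorname{int}\mathcal A_0\cup\operatorname{int}\mathcal A_1).$$
This set is compact and invariant, and it contains $\Omega(f)$. On $\Gamma$ we have $f=f_*$, so $h^2$ is $f$-invariant there.

The set $\Gamma$ contains a boundary circle of $\mathcal A_0$, on which $h^2$ has degree one. Therefore the sets
$$\Gamma\cap(h^2)^{-1}(y),\qquad y\in\mathbb T,$$
are nonempty, compact, invariant and pairwise disjoint. Each contains a minimal set, so there are uncountably many minimal sets. Finally, $h^2$ is a nonconstant continuous invariant function on $\Omega(f)$, so $f|_{\Omega(f)}$ is not transitive. This proves Theorem B. ∎
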